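# Vertex deletion to minor-closed classes by local reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morelle, Sau, Stamoulis and Thilikos proved that, for every minor-closed class $\mathcal G$, one can find at most $k$ vertices whose deletion puts an $n$-vertex graph in $\mathcal G$, if such vertices exist, in time $2^{k^{O(1)}}n^2$. We give a short proof from classical theorems on graph minors. The algorithm simplifies small subgraphs by brute force and then branches on vertices of high degree. It never computes a wall or a tree decomposition. A queue-based implementation runs in linear time.

## 1. Introduction

Fix a minor-closed class $\mathcal G$. Constants may depend on $\mathcal G$, and inside $O(\cdot)$ we read $k$ as $\max(k,2)$.

**Theorem 1.** *There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $k\ge0$, finds a set $S$ of at most $k$ vertices with $G-S\in\mathcal G$, or reports that none exists, in time $2^{O(k^8\log k)}\cdot n$.*

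**Previous results.** Sau, Stamoulis and Thilikos [2] obtained time $2^{k^{O(1)}}n^3$. The first main theorem of Morelle, Sau, Stamoulis and Thilikos [1], which is the theorem reproved here, gives $2^{k^{O(1)}}n^2$, with an exponent of $k$ depending on $\mathcal G$. (We do not treat their separate results on elimination distance.) Their method was extended to other modification problems in [3]. Gorsky, Seweryn and Wiederrecht [4] improved one of its ingredients and obtained $2^{O(k^{16})}n^2$. Linear dependence on $n$ was known for special classes, such as planar graphs [5], and was asked for in general in [1]. Even for $k=0$, the best general bound I know of is $n^{1+o(1)}$, due to Korhonen, Pilipczuk and Stamoulis [6].

**What is new.** The main contribution is a simpler proof. The proof in [1] combines:

- a wall-finding algorithm and two algorithmic flat wall theorems;
- a procedure that makes a flat wall homogeneous, which is the step improved in [4];
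- an irrelevant-vertex theorem for homogeneous walls;
- forcing and packing lemmas for canonical partitions;
- the dynamic programming algorithm of Baste, Sau and Thilikos [7].

We use none of these. Our external tools are the classical results (A)–(D) below, on which the earlier proofs also rest. Two arguments do the work. Lemma 5 proves that an irrelevant vertex exists, by Menger's theorem and the pigeonhole principle. Lemma 7, a single induction, shows that it suffices to look for reductions in small subgraphs. The linear running time and the smaller exponent are by-products.

**Borrowed ideas.** Folios and irrelevant vertices come from [8]. The extremal choice in Lemma 4 is the standard way to apply the unique linkage theorem; see [9]. Comparing nested linked cuts goes back to Lagergren [10], and the accounting in Lemma 7 follows Frederickson [11]. Corollary 8 is a variant of the main structural theorem of [7], which we reprove. Recognition by local reductions is due to Arnborg et al. [12]. Keeping one partial solution per behaviour is familiar from [13]. Reducing and then branching on high degrees was used by Fomin et al. [14] for classes excluding a planar graph.

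## 2. Preliminaries

Graphs are finite and simple. A vertex set is *connected* if it induces a connected subgraph. We write $N(C)$ for the set of vertices outside $C$ with a neighbour in $C$. We may assume that $\mathcal G$ is neither empty nor the class of all graphs.

### Cited results

**(A) Excluded minors** [8, XIII and XX; 15]. The class $\mathcal G$ has finitely many excluded minors, each with at most $h$ vertices, say. Membership in $\mathcal G$ can be tested in polynomial time. There is a constant $\delta$ with $|E(G)|\le\delta|V(G)|$ for all $G\in\mathcal G$.

**(B) Unique linkages** [8, XXI]. A *linkage* is a union of disjoint paths, where one-vertex paths are allowed. Its *terminals* are the ends of the paths, and its *pattern* is the set of pairs of ends. There is a function $\omega$ with the following property. If a graph has a spanning linkage with at most $p$ terminals, and no other linkage with that pattern, then its treewidth is at most $\omega(p)$.

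**(C) Flat walls.** Take the grid $[2r]\times[r]$, delete the edges $(x,y)(x,y+1)$ with $x+y$ even, and then delete the two vertices of degree one. An *$r$-wall* is a subdivision of this graph. Its *perimeter* is its outer cycle, and its *corners* are the ends of its first and last rows.

There is a constant $a\ge1$ such that, for $r\ge2$, every $G\in\mathcal G$ of treewidth at least $ar$ has a set $A$ of at most $a$ vertices, a set $Y\subseteq V(G)\setminus A$, and an $r$-wall in $G[Y]$, such that:

- every vertex of $Y$ with a neighbour outside $Y\cup A$ lies on the perimeter;
- $G[Y]$ has no two disjoint paths joining the two pairs of diagonally opposite corners.

This is a weak form of the Flat Wall Theorem [16, Theorem 1.5], combined with the linear grid theorem for minor-free graphs [17].

**(D) Treewidth** [18, Chapter 7]. Let $G$ have treewidth $t$. Any family of pairwise intersecting connected sets can be hit by at most $t+1$ vertices. For every $B\subseteq V(G)$, one can delete at most $t+1$ vertices and split the rest into two sides with no edges between them, each containing at most $\frac23|B|$ vertices of $B$.

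### Pieces

A *piece* is a graph $P$ with a specified independent set $B$, its *boundary*. The other vertices are *inner*, and we rename them freely. For $C\subseteq V(G)$, the piece $G\langle C\rangle$ has inner vertices $C$, boundary $N(C)$, and all edges of $G$ with an end in $C$.

A *context* for $P$ is any graph $K$ containing no inner vertex of $P$. Put
$$K\oplus P=(K\cup P)-(B\setminus V(K)).$$
Thus a context can delete boundary vertices by omitting them. Pieces with the same boundary are *equivalent*, written $P\equiv P'$, if $K\oplus P\in\mathcal G\iff K\oplus P'\in\mathcal G$ for every context $K$.

A vertex $v\in C$ is *$k$-irrelevant in $C$* if
$$G\langle C\rangle-S-v\ \equiv\ G\langle C\rangle-S\qquad\text{for all }S\subseteq C\text{ with }|S|\le k.$$
Everything outside $C$ can be absorbed into the context, which gives two facts. First, a vertex that is $k$-irrelevant in $C$ is $k$-irrelevant in every superset of $C$. Second, if $C$ is a set of inner vertices of a piece $P$, then replacing $P\langle C\rangle$ by an equivalent piece preserves the equivalence class of $P$.

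A *rooted minor* of $P$ is obtained by deleting edges, deleting inner vertices and contracting edges, without ever identifying two boundary vertices. Boundary vertices keep their names and may become adjacent. The *folio* of $P$ is the set of its rooted minors with at most $h$ inner vertices. Its cardinality is bounded in terms of $|B|$ and does not change when the boundary is renamed.

**Lemma 2.** *Pieces with the same folio are equivalent. Hence each boundary admits only finitely many equivalence classes.*

*Proof.* Take a model of an excluded minor in $K\oplus P$. Within $P$, contract each branch set that consists only of inner vertices to a single vertex. Contract the inner vertices of every other branch set onto boundary vertices of that set, and delete unused inner vertices. This gives a member $F$ of the folio such that $K\oplus F$ still has the excluded minor. If $F$ is a rooted minor of $P'$, then $K\oplus F$ is a minor of $K\oplus P'$. ∎

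## 3. Irrelevant vertices

A *flat grid* of order $r$ in $G$ consists of a set $A$ of at most $a$ vertices and disjoint nonempty connected sets $V_x\subseteq V(G)\setminus A$ for $x\in[r]^2$, called *cells*, such that:

- cells at adjacent grid positions are joined by an edge;
- if $x$ is not on the border of $[r]^2$, then every neighbour of $V_x$ lies in $A$ or in a cell $V_y$ with $\|x-y\|_\infty\le1$.

Every square subgrid of a flat grid is a flat grid.

**Lemma 3.** *For $r\ge2$, every $G\in\mathcal G$ of treewidth at least $ar$ has a flat grid of order $r$.*

*Proof.* Apply (C). Put the wall vertices $(2i-1,j)$ and $(2i,j)$, where present, in cell $(i,j)$. Put the subdividing vertices of each edge in the cell of one of its ends. The perimeter then lies in border cells, and the corners lie in corner cells. Grow the cells, keeping them connected and disjoint, until they cover the component of $G[Y]$ containing the wall. Now every neighbour of a non-border cell lies in a cell or in $A$.

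Suppose that a non-border cell $V_x$ is adjacent to $V_y$, with $\|x-y\|_\infty\ge2$. By symmetry, some column has $x$ strictly to its left and $y$ strictly to its right, and $y$ is not in the bottom row. Walk from the top-left corner along the top row, down that column, and along the bottom row to the bottom-right corner. The unused positions form two rectangles. One contains $x$ and the bottom-left corner, and the other contains $y$ and the top-right corner. The edge between $V_x$ and $V_y$ joins them. This gives the two disjoint paths forbidden by (C). ∎

**Lemma 4.** *There is a constant $w$ with the following property. If $G\notin\mathcal G$ and $Q_1,\dots,Q_w$ are disjoint connected sets in $G$, then $G$ has a subgraph $M\notin\mathcal G$ that does not contain $w$ disjoint paths each meeting every $Q_i$.*

*Proof.* Take a minimal model of an excluded minor. It consists of at most $h$ trees, each with at most $h$ leaves, and edges joining them. Let $E_0$ be the set of its edges incident with an end of a joining edge or with a vertex of degree at least three. Deleting $E_0$ leaves a linkage $L_0$ with at most $p=p(h)$ terminals, and these include all ends of edges in $E_0$. Thus $L\cup E_0\notin\mathcal G$ for every linkage $L$ in $G$ with the pattern of $L_0$.

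Put $w=p+2\omega(p)+3$. Discard the at most $p$ sets $Q_i$ containing a terminal, and let $Q$ be the union of the remaining graphs $G[Q_i]$. Choose a linkage $L$ with the pattern of $L_0$ that has as few edges outside $Q$ as possible, and put $M=L\cup E_0$. Suppose that $M$ has $w$ paths as in the statement. At least $w-p$ of them avoid the terminals and so lie in $L$.

In $L\cup Q$, contract all edges of $L\cap Q$. Then contract the vertices outside $L$ onto $L$, along edges of $Q$. In the resulting graph $J$, the image $L'$ of $L$ is a spanning linkage whose edges are the edges of $L$ outside $Q$. Any linkage in $J$ with the same pattern lifts to one in $L\cup Q$ by adding edges of $Q$. By the choice of $L$, it must use every edge of $L'$, and hence it equals $L'$. So $\operatorname{tw}(J)\le\omega(p)$ by (B).

Each vertex of $J$ lies in the image of at most one remaining $Q_i$. It also lies in the images of at most two of our paths, because a subpath of $L$ inside one $Q_i$ meets at most two of them. Consider the unions of one path image and one set image. They are connected and pairwise intersecting. Since $w-p>2(\omega(p)+1)$, no $\omega(p)+1$ vertices hit them all. This contradicts (D). ∎

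**Lemma 5.** *There is $g=g(k)=O(k^2)$, with $g>k+1$, such that if $U$ is the union of the cells of a flat grid of order $g$ in a graph $G$, then some vertex is $k$-irrelevant in $U$.*

The plan is to turn vertices that are not irrelevant into nested pieces with boundaries of constant size. Among comparable pieces the folio grows strictly as we move outwards, and this can happen only a constant number of times.

*Proof.* Choose a constant $c\ge2$ larger than the number of possible triples $(A',t,\mu)$, where $A'\subseteq A$, $0\le t<w$, and $\mu$ is the cardinality of the folio of a piece with at most $a+w$ boundary vertices. Put
$$\rho=w(w+1),\qquad \lambda=(k+1)(2\rho+1),\qquad b=(c+2)\lambda,\qquad g=(2k+1)c\,(2b+1).$$
Suppose that no vertex is $k$-irrelevant in $U$.

**Step 1: nested regions.** Cut the grid into $(2k+1)c$ vertical strips of width $2b+1$, and likewise into horizontal strips. In each vertical strip, choose a vertex $v$ in the central cell of its intersection with the top horizontal strip. Since $v$ is not $k$-irrelevant, there are a set $S\subseteq U$ with $|S|\le k$ and a graph $G'=K\oplus(G\langle U\rangle-S)$ such that $G'\notin\mathcal G$ and $G'-v\in\mathcal G$.

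Draw an arc from each vertical strip to the other vertical strips met by its set $S$. A digraph of out-degree at most $k$ is $(2k+1)$-colourable. So there are $c$ strips, numbered $1,\dots,c$, with data $(v_i,S_i,G_i)$, such that $S_i$ avoids strip $j$ whenever $j\ne i$. Put $A_i=A\cap V(G_i)$. Choose a horizontal strip $T$, other than the top one, that avoids $S_1\cup\dots\cup S_c$.

The *spine* is the middle row of $T$ without its first $b$ and last $b$ positions. *Tooth $i$* runs along the middle column of strip $i$, from the spine to the cell of $v_i$. *Comb $i$* consists of the spine and teeth $1,\dots,i$.

For $u\in U$, let $d_i(u)$ be the distance in the maximum norm from the position of its cell to comb $i$, capped at $b$. For every other vertex put $d_i(u)=b$. The following facts hold.

1. Along an edge of $G_i-A$, the value of $d_i$ changes by at most one. Indeed, cells with $d_i<b$ are not on the border, and the context adds no edges at $U$.
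2. For $0<e<b$, the *ring* $\{u:d_i(u)=e\}$ is connected in $G$. Its positions form a grid cycle around the comb, since the teeth are at least $2b+1$ apart.
3. Let $U_j=\{u:d_j(u)\le(j+1)\lambda\}$. If $j<i$, then $d_i\le d_j\le i\lambda$ on $U_j$. Also $U_j$ avoids $S_i\cup\{v_i\}$, since it lies in the union of $T$ and strips $1,\dots,j$.

**Step 2: a piece for each $i$.** The interval $(i\lambda,(i+1)\lambda]$ contains $2\rho+1$ consecutive integers $e_i-\rho,\dots,e_i+\rho$ that $d_i$ does not take on $S_i$. Call $d_i(u)-e_i$ the *level* of $u$. The rings of levels $-\rho,\dots,\rho$ are connected in $G_i$. Apply Lemma 4 to $G_i$ and the rings of levels $1,\dots,w$, obtaining $M$.

For $x=w,2w,\dots,\rho$, let $\kappa(x)$ be the maximum number of disjoint paths in $M-A$ from level at most $-x$ to level at least $x$. These $w+1$ numbers are non-increasing, and by (1) they are less than $w$. Hence some $x=x_i\le\rho-w$ satisfies $\kappa(x)=\kappa(x+w)=:t_i$. By Menger's theorem, a set $Z_i$ of $t_i$ vertices meets all paths in $M-A$ from level at most $-x$ to level at least $x$.

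Let $H$ be the union of $M$ and the subgraph of $G_i$ induced by $A_i$ and the vertices of level at most $-x$. Then $Z_i$ also meets all such paths in $H-A$. Let $I_i$ be the union of the components of $H-A-Z_i$ that contain a vertex of level at most $-x$. Define the piece $P_i$ to have inner vertices $I_i$, boundary $Z_i\cup A_i$, and all edges of $H$ with an end in $I_i$.

Take $t_i$ disjoint paths in $M-A$ from level $-x-w$ to level $x+w$ that stay between these levels. Each has a subpath from level $-x$ to level $x$ that stays between those levels. So each path contains exactly one vertex of $Z_i$, and all vertices of $Z_i$ have levels in $[-x,x]$. Consequently:

4. Every vertex of $G_i$ of level less than $-x$ lies in $I_i$, and all its edges in $G_i$ lie in $P_i$. Every vertex of $I_i\cup Z_i$ has level at most $x$.
5. The set $Z_i$ cuts each of the $t_i$ paths in two. The *inner half* lies in $P_i$ and meets all $w$ *inner rings*, those with levels in $[-x-w,-x)$. The *outer half* avoids $I_i$ and meets all $w$ *outer rings*, those with levels in $(x,x+w]$.

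In particular $v_i\in I_i$. We have $(H-I_i)\oplus P_i=H\notin\mathcal G$, whereas $H-v_i\subseteq G_i-v_i\in\mathcal G$. By Lemma 2,
$$|\operatorname{folio}(P_i-v_i)|<|\operatorname{folio}(P_i)|.\tag{$*$}$$

**Step 3: comparing two pieces.** By the choice of $c$, there are $j<i$ with $A_j=A_i$, $t_j=t_i=:t$ and $|\operatorname{folio}(P_j)|=|\operatorname{folio}(P_i)|$. By (3) and (4), the graph $P_i-v_i$ contains $G[U_j]$ and all edges of $G$ between $U_j$ and $A_i$. In particular it contains $P_j$.

In each of the $w$ rows just above the spine, take the segment of cells lying $e$ columns to the left of the spine's left end, for $e_j+x_j<e<e_i-x_i$. These cells lie in $T$ and have $d_i=d_j=e$. Note that $e_j+x_j+w\le i\lambda<e_i-x_i-w$. By (3)–(5), the graph $P_i-v_i-A_i-I_j$ contains the following five families:

- the inner halves for $i$;
- the inner rings for $i$;
- the $w$ row segments;
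- the outer rings for $j$;
- the outer halves for $j$.

Each family consists of at least $t$ disjoint connected sets, and each member meets every member of the next family. A set of fewer than $t$ vertices misses a member of every family, so it does not separate $Z_i$ from $Z_j$. By Menger's theorem, this graph has $t$ disjoint paths from $Z_i$ to $Z_j$.

Contracting these paths shows that $P_j$, with its boundary renamed, is a rooted minor of $P_i-v_i$. Thus $|\operatorname{folio}(P_j)|\le|\operatorname{folio}(P_i-v_i)|$, which contradicts $(*)$. ∎

Because we compare only the cardinalities of folios, it does not matter how the paths match $Z_i$ with $Z_j$. This is why no topological rerouting is needed.

Put $\beta=\beta(k)=2ag(k)$ and $\tau=\tau(k)=(50\beta)^2=O(k^4)$.

**Corollary 6.** *Let $G\in\mathcal G$ and $X\subseteq V(G)$. If no component $D$ of $G-X$ has a vertex that is $k$-irrelevant in $D$, then $\operatorname{tw}(G)<\beta\sqrt{|X|+1}$.*

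*Proof.* Otherwise Lemma 3 gives a flat grid of order $g\lceil\sqrt{|X|+1}\,\rceil$. It has more than $|X|$ disjoint subgrids of order $g$. One of them avoids $X$ and so lies in a component of $G-X$. Apply Lemma 5. ∎

## 4. From small sets to all sets

**Lemma 7.** *Let $q\ge1$ and $Y\subseteq V(G)$, with $G\langle Y\rangle\in\mathcal G$. Suppose that every $C\subseteq Y$ with $|N(C)|\le\tau$ and $|C|\le2q\tau$ satisfies:*

- *(a) $|C|\le q$;*
- *(b) if $C$ is connected, no vertex is $k$-irrelevant in $C$.*

*Then $|Y|\le q\,(|N(Y)|+\tau)$.*

*Proof.* A *division* of $C\subseteq Y$ is a partition of $C$ into a set $X$ and *parts*, such that there are no edges between different parts and each part $D$ has $|D|\le q$ and $|N(D)|\le\tau$. Its *cost* is $|X|$ plus the number of parts. Thus $|C|$ is at most $q$ times the cost.

Put $\varphi(t)=t-27\beta\sqrt t$. For $t\ge\tau/3$, this function is increasing and $1\le\varphi(t)\le t$. It suffices to prove the following by induction on $|C|$:

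> For $C\subseteq Y$ and real $t\ge\max(|N(C)|,\tau/3)$, the set $C$ has a division of cost at most $\varphi(t)$.

This is trivial for $C=\emptyset$. Otherwise pick $u\in C$, apply induction to $C\setminus\{u\}$, and add $u$ to the set $X$. This gives a *rough* division of $C$, of cost at most $\max(|N(C)|,\tau)+2$.

If $|N(C)|\le\tau$, the rough division shows that $|C|\le q(\tau+2)\le2q\tau$. By (a), $C$ itself can serve as the only part, at cost $1$.

Otherwise we may assume $t=|N(C)|>\tau$. Let $X$ come from the rough division. Every component of $G\langle C\rangle-(X\cup N(C))$ is a component of a part, so (b) applies to it. Corollary 6 gives
$$\operatorname{tw}(G\langle C\rangle)+1<\beta\sqrt{2t+3}+1\le z:=3\beta\sqrt t.$$
Apply (D) to $G\langle C\rangle$ and $B=N(C)$. After deleting at most $z$ vertices, $C$ splits into non-adjacent sets $C_1,C_2$ with
$$|N(C_1)|\le\alpha t+z,\qquad |N(C_2)|\le(1-\alpha)t+z,$$
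for some $\alpha\in[\frac13,\frac23]$. Both bounds are at least $\tau/3$. Both are less than $t$, so $C_1,C_2\ne C$ and induction applies. Combine the two divisions, adding the deleted vertices of $C$ to $X$. Since $\sqrt\alpha+\sqrt{1-\alpha}\ge\frac43$, the cost is at most
$$z+\varphi(\alpha t+z)+\varphi((1-\alpha)t+z)\le t+3z-36\beta\sqrt t=\varphi(t).\qquad∎$$

**Corollary 8.** *There is a constant $\gamma\ge1$ such that every piece in $\mathcal G$ with $t$ boundary vertices is equivalent to a piece in $\mathcal G$ with at most $\gamma(t+1)$ inner vertices.*

*Proof.* By Lemma 2, there is a constant $q\ge1$ such that every piece in $\mathcal G$ with at most $\tau(0)$ boundary vertices is equivalent to one with at most $q$ inner vertices.

Let $P$ be a piece equivalent to the given one whose set $Y$ of inner vertices is smallest. Using the edgeless graph on the boundary as a context shows that $P\in\mathcal G$. The hypotheses of Lemma 7 hold for $P$ and $Y$ with $k=0$: a failure of (a) would let us shrink $P$ by a replacement, and a failure of (b) by a deletion. So $|Y|\le q(t+\tau(0))$. ∎

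## 5. The algorithm

An *instance* is a triple $(G,R,k)$ with $R\subseteq V(G)$. A *solution* is a set $S\subseteq R$ with $|S|\le k$ and $G-S\in\mathcal G$. Initially $R=V(G)$.

Put $\ell=\gamma(\tau+1)$. Corollary 8 has two consequences for pieces with a given boundary $B$ of size at most $\tau$.

- **There are few classes.** A class containing a member of $\mathcal G$ contains a graph with $O(\tau)$ vertices and edges. So there is $m=2^{O(\tau\log\tau)}$ that is at least $k$ times the number of these classes.
- **Equivalence can be tested.** A context $K$ that distinguishes two pieces lies in $\mathcal G$, because one of the two glued graphs does. We may therefore replace $K\langle V(K)\setminus B\rangle$ by an equivalent piece with at most $\ell$ inner vertices. So it suffices to try $2^{O(\tau^2)}$ contexts, using (A). This holds whether or not the two pieces lie in $\mathcal G$.

### Three rules

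Let $C\subseteq V(G)$ with $|N(C)|\le\tau$.

**Rule 1.** If a vertex is $k$-irrelevant in $C$, delete it from $G$ and from $R$.

**Rule 2.** Group the sets $S\subseteq C\cap R$ of size at most $k$ by the equivalence class of $G\langle C\rangle-S$. Choose a smallest set in each group, breaking ties in a fixed way. Remove from $R$ all vertices of $C$ that lie in no chosen set.

**Rule 3.** Let $C_0$ be the union of the components of $G[C]$ that avoid $R$. If $|C_0|>\ell$ and $G\langle C_0\rangle$ is equivalent to a piece with at most $\ell$ inner vertices, replace it by that piece. The new vertices are not put in $R$.

Each rule preserves solvability, and every solution of the new instance is a solution of the old one. This follows from the identity
$$G-S=(G-C-S)\oplus\bigl(G\langle C\rangle-(S\cap C)\bigr).$$
For Rule 1, use the definition of irrelevance. For Rule 2, exchange $S\cap C$ for the chosen set of its group. For Rule 3, use the identity with $C_0$, which $S$ avoids. Every change decreases $|V(G)|+|R|$, so there are at most $2n$ changes.

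### Where the rules are applied

Put
$$q_1=2^\tau\ell,\qquad q_2=2^\tau m+q_1(2^\tau m+2\tau),\qquad s=2\tau q_2.$$
Then $s=2^{O(\tau\log\tau)}$ and $s>k+m+\ell$.

A *blob* is a nonempty connected set $D$ with $|D|\le s$ and $|N(D)|\le\tau$. For each set $B$, list the blobs with neighbourhood exactly $B$, in any order. They are components of $G-B$, so they are disjoint. To form a *test set*, take the first $s$ blobs of a list (all of them if there are fewer), omit at most $k$, and take the union of the rest. The instance is *reduced* if no rule changes it when applied to a test set.

**Lemma 9.** *Let $S$ be a solution of a reduced instance. Let $\Delta$ be the largest degree of a vertex of $S$, with $\Delta=0$ if $S=\emptyset$. Then $|V(G)|\le s(\Delta+1)$.*

*Proof.* For a list whose set $B$ avoids $S$, let $C_B$ be the test set obtained by omitting the blobs that meet $S$. Then $G\langle C_B\rangle\subseteq G-S$ lies in $\mathcal G$. Since the instance is reduced:

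- no vertex is $k$-irrelevant in $C_B$;
- $|C_B\cap R|\le m$;
- the components of $C_B$ that avoid $R$ have at most $\ell$ vertices in total.

Thus $C_B$ consists of at most $m+\ell<s-k$ blobs. So the list has fewer than $s$ entries, and $C_B$ contains every blob with neighbourhood $B$ that avoids $S$.

Let $Y=V(G)\setminus(S\cup N(S))$, so that $G\langle Y\rangle\in\mathcal G$. Consider any $C\subseteq Y$ with $|C|\le s$ and $|N(C)|\le\tau$. Each component of $C$ is a blob, and hence a component of $C_B$ for one of the at most $2^\tau$ sets $B\subseteq N(C)$. Therefore:

- (i) if $C$ is connected, no vertex is $k$-irrelevant in $C$;
- (ii) $|C\cap R|\le2^\tau m$;
- (iii) if $C\cap R=\emptyset$, then $|C|\le q_1$.

These statements hold for every such $C$. By (i) and (iii), Lemma 7 applies to $C\setminus R$ with $q=q_1$. By (ii), this set has at most $\tau+2^\tau m$ neighbours. Hence
$$|C|\le2^\tau m+q_1(2^\tau m+2\tau)=q_2.$$
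So Lemma 7 applies to $Y$ with $q=q_2$. Since $N(Y)\subseteq N(S)$ and $k\le\tau$,
$$|V(G)|\le k+k\Delta+q_2(k\Delta+\tau)\le s(\Delta+1).\qquad∎$$

### Proof of Theorem 1

A solvable instance has at most $(k+\delta)|V(G)|$ edges. We check this before and after step 1 below, and reject as soon as the count is exceeded.

1. Apply the rules to test sets until the instance is reduced.
2. If $|V(G)|\le s$ and $G\in\mathcal G$, return $\emptyset$. Otherwise, if $k=0$, reject.
3. For each $v\in R$ with $\deg(v)+1\ge|V(G)|/s$, solve $(G-v,R\setminus\{v\},k-1)$ recursively. If a call returns $S$, return $S\cup\{v\}$. If all calls reject, reject.

**Correctness.** Every returned set is a solution. Conversely, by Lemma 9, an empty solution is found in step 2, and a nonempty solution contains a vertex tried in step 3.

**Running time.** Write $f$ for any quantity bounded by $2^{O(\tau^2\log\tau)}=2^{O(k^8\log k)}$. By the edge bound, step 3 tries at most $s(2k+2\delta+1)$ vertices. The recursion has depth at most $k$, so there are at most $f$ calls. It remains to implement step 1.

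We enumerate the blobs containing a vertex $u$ as in [19]. Start with $D=\{u\}$ and $B=\emptyset$. Repeatedly take a neighbour of $D$ outside $B$, and branch on whether it joins $D$ or $B$. Output $D$ when there is no such neighbour, and abandon the branch when $|D|>s$ or $|B|>\tau$. A branch makes at most $s+\tau$ decisions, of which at most $\tau+1$ choose $B$. Finding the next neighbour requires reading only $O((s+\tau)^2)$ adjacency-list entries. So the search takes time $f$.

A list gives at most $(s+1)^k$ test sets, each of size at most $s^2$. Trying all three rules on all of them by exhaustive search takes time $f$. Thus all lists can be built, using radix sort, and examined in time $fn$. Starting afresh after each change gives total time $fn^2$. **This already proves the theorem of [1].**

For linear time, keep a queue of lists to be examined, as in [12]. Initially it contains all nonempty lists. A rule applied to $C$ changes incident edges or membership in $R$ only at vertices of $C\cup N(C)$ and at new vertices. Blobs avoiding these vertices, and their pieces, are unaffected. Remove the at most $f$ affected blobs from their lists, enumerate and insert the blobs that now contain one of these vertices, and queue the lists that changed. When the queue is empty, the instance is reduced.

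We use doubly linked lists with cross pointers, and new vertices reuse the names of removed ones. The list for $B$ is located through a trie on the sorted tuple $B$. Its nodes are arrays indexed by vertices, which on a RAM need no initialization [20, Exercise 2.12]. Each change therefore costs time $f$, and the total time is $fn$. ∎

**Remarks.** The membership test (A) is run only on graphs whose size is bounded in terms of $k$. The case $k=0$ therefore gives linear-time recognition of every minor-closed class. The trie uses an address space of size $fn^2$, of which only $fn$ cells are touched. A balanced search tree gives space $fn$ and time $fn\log n$ instead.
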